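\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\def\diag{\operatorname{diag}}
\numberwithin{equation}{section}
\begin{document}

\title{On the number of small values of $x^3-y^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Hall's problem asks how closely, and how often, a cube can approach a square without being equal to it. Elkies showed that the inequality $0<|x^3-y^2|\ll x^{1/2}$ has at most $X^{1/2+o(1)}$ solutions with $x\le X$. The exponent $1/2$ is a natural barrier, since it is the exponent for the trivial solutions of $x^3=y^2$. In this work we break the barrier. We obtain an asymptotic formula for the number of solutions of $0<|x^3-y^2|\le \kappa x^\theta$ whenever $141/142<\theta\le 3/2$, and the upper bound $X^{35/71+\eps}$ for smaller $\theta$. It follows that almost all Mordell curves $y^2=x^3+m$ have no integral point in the range allowed by Hall's conjecture.
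\end{abstract}
\maketitle

\section{Introduction}\label{intro}

The difference between a cube and a square is either zero or, conjecturally, rather large. In the form in which it is usually stated today, the conjecture of Hall \cite{Ha} asserts that
\begin{equation}\label{hall}
|x^3-y^2|\gg_\eps x^{1/2-\eps}
\end{equation}
for all positive integers with $x^3\ne y^2$. It is a consequence of the $abc$ conjecture (see Lang \cite{La}), and Danilov \cite{Da} showed that the exponent $1/2$ cannot be increased. This paper concerns the corresponding counting problem.

For fixed real numbers $\kappa>0$ and $\theta$, let $\cN(X;\kappa,\theta)$ be the number of pairs of positive integers $(x,y)$ such that
$$x\le X,\qquad 0<|x^3-y^2|\le \kappa x^\theta .$$
This is a question about the distribution of $x^{3/2}$ modulo one, in an interval of length about $x^{\theta-3/2}$ around zero. For $1/2<\theta\le 3/2$, a computation of area suggests that $\cN(X;\kappa,\theta)$ has order $X^{\theta-1/2}$.

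We first recall what is known. The best upper bound for small $\theta$ of which we are aware is due to Elkies \cite{El}.

\begin{theorem}[Elkies]\label{elkies}
For each $\kappa>0$ one has $\cN(X;\kappa,1/2)\ll X^{1/2}(\log X)^{O(1)}$.
\end{theorem}

Elkies reduces the problem to the examination of about $X^{1/2}$ translated lattices of rank three, each of which is the symmetric square of a lattice of rank two. The natural scale for his method is $\theta=1$, and the bound does not improve as $\theta$ decreases. There is a reason for this. The curve $y^2=x^3$ itself has about $X^{1/2}$ integer points $(t^2,t^3)$ with $x\le X$. When $\theta<1$ these should outnumber all the other integer points near the curve, so a better bound requires an argument that separates the two kinds of points.

Our main result goes past this barrier.

\begin{theorem}\label{main}
Fix $\kappa>0$. Then, as $X\to\infty$, we have the following.
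\begin{enumerate}
\item\label{main1} If $\frac{141}{142}<\theta\le\frac32$ and $\theta\ne1$, then
$$\cN(X;\kappa,\theta)\sim\frac{\kappa}{\theta-1/2}\,X^{\theta-1/2}.$$
\item\label{main2} If $2\sqrt{\kappa/3}$ is not an integer, and $\lambda$ is its integer part, then
$$\cN(X;\kappa,1)\sim\big(2\kappa+\lambda+\lfloor\lambda/2\rfloor\big)X^{1/2}.$$
\item\label{main3} If $\theta\le\frac{141}{142}$, then $\cN(X;\kappa,\theta)\ll_\eps X^{35/71+\eps}$ for every $\eps>0$.
\end{enumerate}
\end{theorem}

Note that $35/71=1/2-1/142$. The substance of part~\ref{main1} is the range $\theta<1$. The additional term in part~\ref{main2} is the contribution of the polynomial families
\begin{equation}\label{family}
x=t^2+l,\qquad y=t^3+\tfrac32tl,\qquad x^3-y^2=\tfrac34l^2t^2+l^3\qquad(tl\text{ even}).
\end{equation}

The exponent $1/2$ is critical for a second reason. By \eqref{hall}, the integral points on the Mordell curves $y^2=x^3+m$ with $0<|m|\le Y$ should satisfy $x\ll Y^{2+\eps}$. A bound of size $X^{1/2}$ therefore just fails to show that most of these curves have no such point. We obtain the following.

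\begin{corollary}\label{mordell}
Let $\eps>0$ and $X,Y\ge1$.
\begin{enumerate}
\item\label{cor1} The number of $(x,y)\in\Z^2$ with $x\le X$ and $0<|x^3-y^2|\le Y$ is
$$O_\eps\big(Y^{5/6}+X^{35/71+\eps}\big).$$
\item\label{cor2} Fix $\tau<2+\frac1{35}$. The integers $m$ for which $y^2=x^3+m$ has an integral point with $x\le|m|^\tau$ form a set of density zero.
\item\label{cor3} Assume \eqref{hall}. Then $O_\eps(Y^{70/71+\eps})$ integers $m$ with $|m|\le Y$ are the difference of a square and a cube. The same bound holds for the number of elliptic curves over $\Q$ whose minimal discriminant is at most $Y$ in absolute value.
\end{enumerate}
\end{corollary}

Only part~\ref{cor3} of the Corollary is conditional. The exponent expected there is $5/6$; see Brumer and McGuinness \cite{Br-M}. Our saving is small, and we obtain no asymptotic formula for $1/2<\theta\le141/142$. We also obtain no new lower bound for an individual value of $|x^3-y^2|$.

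We divide the proof of Theorem~\ref{main} into two statements. The first is a smoothed form of it. Put $c_l=1$ if the integer $l$ is even, and $c_l=1/2$ if it is odd.

\begin{proposition}\label{smooth}
Fix real functions $w\in C_c^\infty((0,\infty))$ and $\phi\in C_c^\infty(\R)$, and fix $\eps>0$. For $N\ge2$ and $N^{-36/71}\le\delta\le1$ we have
\begin{multline}\label{smooth-formula}
\sum_{x\ge1}\sum_{y\in\Z}w\Big(\frac xN\Big)\phi\Big(\frac{x^{3/2}-y}{\delta}\Big)
=\delta N\int w\int\phi\\
+\sum_{l\in\Z}c_l\int_0^\infty w\Big(\frac{u^2}N\Big)\phi\Big(\frac{3l^2}{8u\delta}\Big)\,du
+O\Big(\delta N^{1+\eps}\big(\delta N^{36/71}\big)^{-35/72}\Big).
\end{multline}
\end{proposition}

The term with $l=0$ accounts for the trivial solutions, and the other values of $l$ account for the families \eqref{family}.

The second statement is a bound for the exponential sums that occur in the Fourier expansion of the left side of \eqref{smooth-formula}. Write $e(z)=\exp(2\pi\sqrt{-1}\,z)$. For $q=(A,B,C)\in\Z^3$ and $h\in\Z$, put
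$$D(q)=B^2-AC,\qquad V_h=\{q\in\Z^3: D(q)=h\},$$
and if $A>0$ put
$$\Phi(q)=\frac{3D(q)B-B^3}{6A^2}.$$
A point with $A>0$ is called {\sl admissible} if $3\mid A$ and $2\mid B$. It is called {\sl exceptional} if $B\equiv j\pmod A$ for some integer $j$ with $j^2=D(q)$. Define
\begin{equation}\label{def-T}
T_h(K,W)=\sum_q W(A/K)\,e(\Phi(q)),
\end{equation}
where $q$ runs over the admissible points of $V_h$ that satisfy $0\le B<2A$ and are not exceptional. The trivial bound for this sum is $K^{1+\eps}$.

\begin{proposition}\label{expsum}
Let $K\ge1$ and $|h|\le K^{1/60}$. Let $W$ be a smooth function supported in $[1/2,2]$ whose derivatives of order at most six are bounded by $1$. Then
\begin{enumerate}
\item\label{exp1} $T_h(K,W)\ll_\eps K^{47/48+\eps}$ if $h$ is not a square;
\item\label{exp2} $T_h(K,W)\ll_\eps K^{71/72+\eps}$ if $h$ is a square, possibly zero.
\end{enumerate}
\end{proposition}

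The proof of Proposition~\ref{expsum} combines several known ideas. We cut the range of $B/A$ into short arcs, on each of which $\Phi$ is nearly linear, and apply a large sieve inequality. This follows the pattern of the method of Bombieri and Iwaniec \cite{B-I}. The arcs are moved to a common position by the symmetric square action of $SL_2(\Z)$, whose relevance to Hall's problem was found in \cite{El}; compare the treatment of $\sqrt n$ modulo one by Elkies and McMullen \cite{E-M}. We are then left with a moment of a linear exponential sum over points of $V_h$. The fourth moment recovers exactly the trivial bound, and the saving comes from the sixth. The use of incidence geometry for such moments is taken from work on lattice points on circles and spheres by Bombieri and Bourgain \cite{B-B}, Benatar and Maffucci \cite{Be-M} and Mudgal \cite{Mu}. Our quadrics may contain lines, so we prove the estimate that we need.

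The paper is arranged as follows. Section~\ref{basic} contains the notation and the sixth moment estimate. In Section~\ref{fourier} we expand the counting function in a Fourier series, arrive at the points of $V_h$ by two applications of Poisson summation, and evaluate the term that comes from the exceptional points. Section~\ref{arcs} carries out the dissection into arcs and proves Proposition~\ref{expsum}, part~\ref{exp1}. When $h$ is a square the quadric contains rational lines; these are treated in Section~\ref{square}, where we prove part~\ref{exp2}. In Section~\ref{final} we deduce Proposition~\ref{smooth}, Theorem~\ref{main} and Corollary~\ref{mordell}.

\section{Notation, Integer Points on the Quadric $V_h$}\label{basic}

We write $\|z\|$ for the distance from $z$ to the nearest integer, and $\widehat f(\xi)=\int f(z)e(-\xi\cdot z)\,dz$. The letter $\eps$ denotes an arbitrarily small positive number, not always the same. Implied constants may depend on $\eps$ and on fixed test functions. Let $\langle\ ,\ \rangle$ be the symmetric bilinear form on $\R^3$ with $\langle q,q\rangle=D(q)$.

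We need two results from the literature. The first is the divisor bound for binary forms (see Vaughan and Wooley \cite{V-W}, Lemma 3.5). If $a,b,m$ are nonzero integers and $P\ge1$, then
\begin{equation}\label{binary}
\#\{(u,v)\in\Z^2: au^2+bv^2=m,\ |u|,|v|\le P\}\ll(|abm|P)^\eps .
\end{equation}
The second is the partition theorem of Matou\v sek (\cite{Ma}, Theorem 3.1), in dimension four. A hyperplane {\sl crosses} a set if it meets the set but does not contain it.

\begin{theorem}[Matou\v sek]\label{partition}
Let $P\subset\R^4$ be a finite set and let $\sigma$ be an integer with $2\le\sigma<|P|$. Then there are a partition of $P$ into subsets $P_i$ with $\sigma\le|P_i|<2\sigma$, and relatively open simplices $\Delta_i\supset P_i$, possibly of lower dimension, such that every hyperplane crosses $O((|P|/\sigma)^{3/4})$ of the $\Delta_i$.
\end{theorem}

Fix an absolute constant $c_*\ge1$, to be chosen in Section~\ref{arcs}. Suppose that
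$$M\ge2,\qquad 1\le Z\le2M^{1/2},\qquad 2\le\Lambda\le M,\qquad |h|\le M^2 .$$
Put $(X_1,X_2,X_3)=(MZ^2,M,MZ^{-2})$, and let $\cB_Z$ be the box in $\R^3$ given by $|x_\nu|\le c_*X_\nu$ for $\nu=1,2,3$. Call a line in $\R^3$ {\sl long} if it contains more than $\Lambda$ points of $V_h\cap\cB_Z$. Let $\cA_Z$ be the set of points of $V_h\cap\cB_Z$ that lie on no long line. Thus every line contains at most $\Lambda$ points of $\cA_Z$.

\begin{lemma}\label{counts}
We have $|\cA_Z|\ll M^{1+\eps}$ and $|V_h\cap5\cB_Z|\ll M^{1+\eps}Z^2$. Moreover, there is a number $\rho$ with $1\le\rho\ll\Lambda M^\eps$ such that each nonzero $n\in\Z^3$ has at most $\rho$ representations as $x+x'$, and at most $\rho$ representations as $x-x'$, with $x,x'\in\cA_Z$.
\end{lemma}

\begin{proof}
The points of $V_h$ satisfy $x_1x_3=x_2^2-h$. In $5\cB_Z$ there are $O(M)$ values of $x_2$, and each value with $x_2^2\ne h$ gives $O(M^\eps)$ points. The points with $x_2^2=h$ lie on at most four lines parallel to the coordinate axes. These lines contain $O(MZ^2)$ integer points of $5\cB_Z$ and at most $4\Lambda$ points of $\cA_Z$. This proves the first two bounds.

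Suppose that $n=x\pm x'$. The coordinates of $n$ are $O(M^2)$, and $D(x)=D(x-n)=h$. Hence $v=2x-n$ satisfies
\begin{equation}\label{conic}
\langle v,n\rangle=0,\qquad D(v)=4h-D(n).
\end{equation}
If $D(n)=0$, then the restriction of $D$ to the plane $n^\perp$ has rank one, and the solutions of \eqref{conic} lie on at most two lines. If $D(n)\ne0$, the restriction is nondegenerate, and when $D(n)=4h$ the solutions again lie on at most two lines. In these cases there are at most $2\Lambda$ choices for $x$.

In the remaining case, choose an orthogonal basis $e_1,e_2$ of $n^\perp$ consisting of integer vectors of size $M^{O(1)}$. The integers $u_\nu=2\langle v,e_\nu\rangle$ determine $v$, have size $M^{O(1)}$, and satisfy
$$D(e_2)u_1^2+D(e_1)u_2^2=4D(e_1)D(e_2)(4h-D(n))\ne0 .$$
By \eqref{binary} there are $O(M^\eps)$ solutions.
\end{proof}

For $\alpha\in\R^3$ let $f_Z(\alpha)=\sum_{x\in\cA_Z}e(\alpha\cdot x)$. The last assertion of Lemma~\ref{counts} by itself bounds the sixth moment of $f_Z$ by $\Lambda M^{4+\eps}$. The next Lemma lowers the exponent of $M$.

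\begin{lemma}\label{sixth}
We have
$$\int_{[0,1]^3}|f_Z(\alpha)|^6\,d\alpha\ll\Lambda^3Z^{1/2}M^{15/4+\eps}.$$
\end{lemma}

\begin{proof}
Write $\cA=\cA_Z$ and $P=(\cA+\cA)\setminus\{0\}$. The integral equals $\sum_nr(n)^2$, where $r(n)$ is the number of ways to write $n$ as a sum of three elements of $\cA$. According to whether or not the first two summands add up to zero, we have
$$r(n)\le|\cA|\,\mathbf 1_\cA(n)+\rho\,|P\cap(n-\cA)| .$$
Hence the integral is $O(|\cA|^3+\rho^2E)$, where
$$E=\sum_{n\in\Z^3\cap3\cB_Z}|P\cap(n-\cA)|^2 .$$
For any subset $P'$ of $P$, counting the solutions of $p+x=p'+x'$ gives
\begin{equation}\label{pairs}
\sum_n|P'\cap(n-\cA)|^2\le|P'||\cA|+\rho|P'|^2 .
\end{equation}

Let $\sigma=2+|V_h\cap5\cB_Z|$. If $|P|\le\sigma$, then \eqref{pairs} gives
\begin{equation}\label{E-bound}
E\ll|\cA|^3+\rho\,|P|^{7/4}\sigma^{1/4}.
\end{equation}
We show that this also holds when $|P|>\sigma$. Embed $P$ in $\R^4$ by $p\mapsto(p,D(p))$ and apply Theorem~\ref{partition}. For $n\in\Z^3\cap3\cB_Z$, the condition $D(n-p)=h$ says that the image of $p$ lies on the hyperplane
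$$\Pi_n=\{(p,z)\in\R^4: D(n)-2\langle n,p\rangle+z=h\}.$$
Since $n-P\subset5\cB_Z$, this hyperplane contains the images of fewer than $\sigma$ points of $P$. It therefore contains none of the $\Delta_i$. It follows that if $P_i$ meets $n-\cA$, then $\Pi_n$ crosses $\Delta_i$, and this happens for $O((|P|/\sigma)^{3/4})$ values of $i$. By the Cauchy--Schwarz inequality, \eqref{pairs} and the inequality $|\cA|\le\sigma$,
$$E\ll\Big(\frac{|P|}{\sigma}\Big)^{3/4}\sum_i\big(|P_i||\cA|+\rho|P_i|^2\big)
\ll\Big(\frac{|P|}{\sigma}\Big)^{3/4}\rho\,\sigma|P| .$$
This proves \eqref{E-bound}. By Lemma~\ref{counts} we have $|P|\ll M^{2+\eps}$, $\sigma\ll M^{1+\eps}Z^2$ and $\rho\ll\Lambda M^\eps$, and the result follows.
\end{proof}

\section{The Fourier Expansion of the Counting Function}\label{fourier}

Let $w,\phi,N,\delta$ be as in Proposition~\ref{smooth}. By Poisson summation in $y$, the left side of \eqref{smooth-formula} is equal to
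\begin{equation}\label{expansion}
\delta\sum_{k\in\Z}\widehat\phi(\delta k)S(k),\qquad S(k)=\sum_{x\ge1}w(x/N)\,e(kx^{3/2}).
\end{equation}
The term $k=0$ is $\delta N\int w\int\phi+O(1)$, and $S(-k)=\overline{S(k)}$. Put $G(u)=w(u^2/N)\,u^{1/2}$ for $u>0$, and $G(u)=0$ for $u\le0$. There is a Schwartz function $G_0$, depending only on $w$, such that
\begin{equation}\label{G-hat}
\widehat G(\xi)=N^{3/4}G_0(N^{1/2}\xi).
\end{equation}

Whenever $q=(A,B,C)\in V_h$ and $A>0$ we write $t=B/A$. Then
\begin{equation}\label{Phi-t}
\Phi(q)=-\frac{At^3}6+\frac{ht}{2A},\qquad C=At^2-\frac hA .
\end{equation}
If we replace $B$ by $B+2A$, keeping $A$ and $h$ fixed, then $\Phi$ changes by $-C-2B-4A/3$. This is an integer for admissible points. Thus in \eqref{def-T}, and in the next Lemma, $B$ may be taken modulo $2A$.

\begin{lemma}\label{transform}
Let $k\ge1$ and $A=3k$. Then
$$S(k)=\frac{e(1/8)}{A^{1/2}}\sum_{h\in\Z}\widehat G\Big(\frac h{2A}\Big)\sum_qe(\Phi(q))+O(1),$$
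where $q$ runs over the admissible points of $V_h$ with first coordinate $A$ and with $0\le B<2A$.
\end{lemma}

\begin{proof}
By Poisson summation,
$$S(k)=N\sum_{m\in\Z}\int w(\xi)\,e\big(\Omega(\xi^{3/2}-\mu_m\xi)\big)\,d\xi,\qquad \Omega=kN^{3/2},\quad\mu_m=\frac m{kN^{1/2}}.$$
Fix a compact interval in $(0,\infty)$ whose interior contains $\frac32\xi^{1/2}$ for all $\xi$ in the support of $w$. If $\mu_m$ is outside this interval, two integrations by parts bound the integral by $O(\Omega^{-2}(1+|\mu_m|)^{-2})$. For the other $O(kN^{1/2})$ values of $m$, the stationary phase formula evaluates the integral with an error $O(\Omega^{-3/2})$. The total error is $O(\Omega^{-1/2})$.

Put $B=2m$. The stationary point of $kx^{3/2}-mx$ is at $x^{1/2}=B/A$. There this function has the value $-B^3/6A^2$ and the second derivative $A/(4x^{1/2})$. Hence
$$S(k)=\frac{2e(1/8)}{A^{1/2}}\sum_{B\in2\Z}G\Big(\frac BA\Big)e\Big(-\frac{B^3}{6A^2}\Big)+O(1).$$
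Now replace $B$ by $B+2A\nu$, with $0\le B<2A$ and $\nu\in\Z$. Since $3\mid A$,
$$-\frac{A(t+2\nu)^3}6\equiv-\frac{At^3}6-\frac{\nu B^2}A\pmod1 .$$
Poisson summation in $\nu$ gives
$$\sum_{\nu\in\Z}G(t+2\nu)\,e\Big(-\frac{\nu B^2}A\Big)=\frac12\sum_{C\in\Z}e\Big(\frac{ht}{2A}\Big)\widehat G\Big(\frac h{2A}\Big),\qquad h=B^2-AC .$$
In view of \eqref{Phi-t}, this is the assertion.
\end{proof}

Next we consider the exceptional points. They are the points with $h=j^2$ and $B=rA+j$, where $r,j\in\Z$. With $A=3k$, such a point is admissible exactly when $kr+j$ is even. In that case
\begin{equation}\label{exc-phase}
\Phi(q)=-\frac{r^2(kr+j)}2+\frac{j^3}{3A^2}\equiv\frac{j^3}{3A^2}\pmod1 .
\end{equation}
The number of $r$ modulo $2$ for which $kr+j$ is even is
$$n(k,j)=\begin{cases}1&\text{if $k$ is odd,}\\ 1+(-1)^j&\text{if $k$ is even.}\end{cases}$$
Accordingly, for $k\ge1$ we define
\begin{equation}\label{def-R}
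R(k)=\frac{e(1/8)}{A^{1/2}}\sum_{j\in\Z}n(k,j)\,\widehat G\Big(\frac{j^2}{2A}\Big),\qquad R(-k)=\overline{R(k)} .
\end{equation}

\begin{lemma}\label{secondary}
We have $R(k)\ll N^{3/4}$ for all $k\ne0$, and
$$\delta\sum_{k\ne0}\widehat\phi(\delta k)R(k)=\sum_{l\in\Z}c_l\int_0^\infty w\Big(\frac{u^2}N\Big)\phi\Big(\frac{3l^2}{8u\delta}\Big)\,du+O(\delta N^{3/4}).$$
\end{lemma}

\begin{proof}
Put $I(z)=\int_0^\infty w(u^2/N)\,e(z/u)\,du$. The substitution $u=N^{1/2}/v$ shows that
\begin{equation}\label{I-bound}
I(z)\ll N^{1/2}\big(1+|z|N^{-1/2}\big)^{-2}.
\end{equation}
For $u>0$ we have the Fresnel integral
$$\int_\R e\Big(-\frac{uy^2}{2A}-\xi y\Big)dy=e(-1/8)\Big(\frac Au\Big)^{1/2}e\Big(\frac{A\xi^2}{2u}\Big).$$
Hence the Schwartz function $y\mapsto\widehat G(y^2/2A)$ has the Fourier transform $e(-1/8)A^{1/2}I(A\xi^2/2)$. (To justify the interchange of the integrals, insert a factor $\exp(-\eta y^2)$ and let $\eta\to0$.) Apply Poisson summation to \eqref{def-R}. The dual variable $\xi=l/2$ runs over $\Z$ if $k$ is odd and over $\frac12\Z$ if $k$ is even. Thus
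$$R(k)=\sum_{\substack{l\in\Z\\ kl\text{ even}}}I\Big(\frac{3kl^2}8\Big).$$
This holds for both signs of $k$, and with \eqref{I-bound} it gives the first assertion.

Fix $l$, and put $d=1/c_l$ and $\beta=l^2N^{-1/2}$. The integer $kl$ is even exactly when $d\mid k$. We claim that
\begin{equation}\label{each-l}
\delta\sum_{\substack{k\ne0\\ d\mid k}}\widehat\phi(\delta k)\,I\Big(\frac{3kl^2}8\Big)
=c_l\int_0^\infty w\Big(\frac{u^2}N\Big)\phi\Big(\frac{3l^2}{8u\delta}\Big)\,du+O\Big(\frac{\delta N^{1/2}}{(1+\beta)^{2}}\Big).
\end{equation}
Summing this over $l$ gives the Lemma.

If $\beta>1$, the left side of \eqref{each-l} is within the error term by \eqref{I-bound}. The integral on the right is $O(N^{1/2})$ and vanishes unless $\beta\ll\delta\le1$, so it is also within the error term.

Suppose that $\beta\le1$. We may include the term $k=0$ at the cost of $O(\delta N^{1/2})$. By Poisson summation in $k$, the completed sum is
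$$\frac1d\sum_{n\in\Z}\int_0^\infty w\Big(\frac{u^2}N\Big)\,\phi\Big(\frac1\delta\Big(\frac{3l^2}{8u}-\frac nd\Big)\Big)\,du .$$
The term $n=0$ is the main term. Only $O(1)$ other terms can be nonzero, and they all vanish unless $\beta+\delta\gg1$. Each is $O(N^{1/2}\min(1,\delta/\beta))$, which is then $O(\delta N^{1/2})$. This proves \eqref{each-l}.
\end{proof}

\section{The Sums $T_h(K,W)$ on Short Arcs}\label{arcs}

In this section and the next, $K$, $h$ and $W$ are as in Proposition~\ref{expsum}. We may assume that $K$ is large. Put
$$M=\lceil K^{1/2}\rceil,\qquad L=M^{1/2},\qquad
\Lambda=\begin{cases}2&\text{if $h$ is not a square,}\\ K^{1/72}&\text{if $h$ is a square.}\end{cases}$$
Fix $\psi\in C_c^\infty((-1,1))$ with $\sum_{i\in\Z}\psi(z-i)=1$. For $0\le i<2M$ let $t_i=i/M$, and put
$$\omega_i(q)=W(A/K)\,\psi(M(t-t_i))$$
if $A>0$, and $\omega_i(q)=0$ otherwise. By the periodicity in $B$ noted after \eqref{Phi-t},
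\begin{equation}\label{dissection}
T_h(K,W)=\sum_{0\le i<2M}\ \sum_q\omega_i(q)\,e(\Phi(q)),
\end{equation}
where $q$ now runs over all admissible points of $V_h$ that are not exceptional.

We move each arc to a standard position. Identify $q$ with the symmetric matrix $\left(\begin{smallmatrix}A&B\\ B&C\end{smallmatrix}\right)$. Then $g\in SL_2(\R)$ acts by $g\cdot q=g\,q\,{}^t\!g$ and preserves $D$. Let
$$g_i=\begin{pmatrix}L^{-1}&0\\ -Lt_i&L\end{pmatrix}.$$
For $q\in V_h$ with $A>0$, the coordinates of $y=M^{-1}g_i\cdot q$ are
\begin{equation}\label{y-coords}
y_1=\frac A{M^2},\qquad y_2=\frac{A(t-t_i)}M,\qquad y_3=A(t-t_i)^2-\frac hA .
\end{equation}
If $\omega_i(q)\ne0$, then $1/4\le y_1\le2$, $|y_2|\le2$ and $|y_3|\le3$. Fix $\psi_0\in C_c^\infty((-4,4))$ equal to $1$ on $[-3,3]$. Then on $V_h$ we have
$$\omega_i(q)=F(y),\qquad F(y)=W(M^2y_1/K)\,\psi(y_2/y_1)\,\psi_0(y_3).$$
The derivatives of $F$ of order at most six are $O(1)$.

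The lattice $g_i\Z^2$ has covolume one, so its shortest nonzero vector has length $\lambda_i\le2$. Choose $\gamma_i\in SL_2(\Z)$ so that the first column of $g_i\gamma_i$ is such a vector and the second column has length at most $\lambda_i/2+1/\lambda_i$. Let $Z_i\ge1$ be the power of two with $1<\lambda_iZ_i\le2$. Then
\begin{equation}\label{reduced}
g_i\gamma_i=b_i\,\diag(Z_i^{-1},Z_i),
\end{equation}
where $b_i\in SL_2(\R)$ has columns of length at most $2$. Let ${}^t(c,a)$ be the first column of $\gamma_i$. If $c$ were zero we would have $\lambda_i=L>2$. So, changing the sign of $\gamma_i$ if necessary, we have
\begin{equation}\label{approx}
1\le c\le\frac{2L}{Z_i},\qquad \Big|t_i-\frac ac\Big|\le\frac2{cLZ_i},\qquad \gcd(a,c)=1 .
\end{equation}
In particular $Z_i\le2M^{1/2}$ and $-1\le a/c\le3$. We call $a/c$ the fraction attached to $i$.

Write $q=\gamma_i\cdot x$ with $x\in V_h$, and use the notation of Section~\ref{basic} with $Z=Z_i$. By \eqref{reduced} we have $y=b_i\cdot(x_1/X_1,x_2/X_2,x_3/X_3)$. We now choose the constant $c_*$ so large that $\max_\nu|y_\nu|\le20$ implies $x\in\cB_Z$. Conversely, $x\in\cB_Z$ implies $A\ll K$. We also have
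\begin{equation}\label{weights}
\omega_i(\gamma_i\cdot x)=F_i\Big(\frac{x_1}{X_1},\frac{x_2}{X_2},\frac{x_3}{X_3}\Big),\qquad
\widehat{F_i}(\xi)\ll\prod_{\nu=1}^3(1+\xi_\nu^2)^{-1},
\end{equation}
where $F_i(z)=F(b_i\cdot z)$, and the bound is uniform in $i$. Define
$$U_i=\sum_{\substack{q\in\gamma_i\cdot\cA_{Z_i}\\ q\text{ admissible}}}\omega_i(q)\,e(\Phi(q)).$$
The set $\cA_{Z_i}$ depends on $i$ only through $Z_i$. This allows us to estimate the $U_i$ on average.

\begin{lemma}\label{large-sieve}
We have $\displaystyle\sum_{0\le i<2M}|U_i|\ll\Lambda^{1/2}K^{47/48+\eps}$.
\end{lemma}

\begin{proof}
We begin by making the phase linear. For any real number $t_*$, equation \eqref{Phi-t} gives the identity
\begin{equation}\label{linear}
\Phi(q)=-\frac16\big(t_*^3A-3t_*^2B+3t_*C\big)-\frac{A(t-t_*)^3}6+\frac{h(t-t_*)}{2A}.
\end{equation}
Take $t_*=t_i$. When $\omega_i(q)\ne0$ the last two terms are $O(1/M)$. By Lemma~\ref{counts}, omitting them changes $U_i$ by $O(M^\eps)$. The total change is $O(M^{1+\eps})$, which is acceptable. We detect admissibility by averaging $e(uA/3+vB/2)$ over $u$ modulo $3$ and $v$ modulo $2$. For fixed integers $u$ and $v$, it then suffices to bound $\sum_i|U_i'|$, where
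$$U_i'=\sum_{x\in\cA_{Z_i}}F_i\Big(\frac{x_1}{X_1},\frac{x_2}{X_2},\frac{x_3}{X_3}\Big)e(\alpha_i\cdot x)$$
and $\alpha_i=(\alpha_{i1},\alpha_{i2},\alpha_{i3})\in\R^3$ is defined by
$$\alpha_i\cdot x=-\frac16\big(t_i^3A-3t_i^2B+3t_iC\big)+\frac{uA}3+\frac{vB}2,\qquad (A,B,C)=\gamma_i\cdot x .$$
Since $\gamma_i\cdot(1,0,0)=(c^2,ac,a^2)$, we deduce from \eqref{approx} that
\begin{equation}\label{frequency}
6\alpha_{i1}\equiv-\frac{a^3}c-c^2\Big(t_i-\frac ac\Big)^3=-\frac{a^3}c+O\Big(\frac1M\Big)\pmod1 .
\end{equation}

There are $O(\log K)$ possible values of $Z_i$. Fix one of them, say $Z$, and consider only the indices with $Z_i=Z$. By \eqref{approx}, a given fraction $a/c$ is attached to $O(L/cZ)$ of these indices. For each fraction that occurs, select an index for which $|U_i'|$ is largest, and let $\mathcal I$ be the set of selected indices. By H\"older's inequality,
\begin{equation}\label{holder}
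\sum_{Z_i=Z}|U_i'|\ll\Big(\sum_{c\le2L/Z}c\Big(\frac L{cZ}\Big)^{6/5}\Big)^{5/6}\Big(\sum_{i\in\mathcal I}|U_i'|^6\Big)^{1/6}
\ll\Big(\frac M{Z^2}\Big)^{5/6}\Big(\sum_{i\in\mathcal I}|U_i'|^6\Big)^{1/6}.
\end{equation}

Next we show that the numbers $\alpha_{i1}$, $i\in\mathcal I$, are well spaced modulo one. The fraction $a^3/c$ is in lowest terms and has denominator at most $2L$. Two such fractions that are distinct modulo one are at distance at least $1/4M$ in $\R/\Z$. Also, each residue class prime to $c$ has $O(c^\eps)$ cube roots, and $-1\le a/c\le3$. Hence each value of $a^3/c$ modulo one arises from $O(M^\eps)$ fractions $a/c$. By \eqref{frequency}, every interval of length $1/M$ in $\R/\Z$ contains $\alpha_{i1}$ for $O(M^\eps)$ indices $i\in\mathcal I$. Since $X_1\ge M$, it follows that
\begin{equation}\label{spacing}
\sum_{i\in\mathcal I}\frac1{1+X_1^2\|z-\alpha_{i1}\|^2}\ll M^\eps\qquad\text{for all }z\in\R .
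\end{equation}

By Fourier inversion,
$$U_i'=\int_{\R^3}\widehat{F_i}(\xi)\,f_Z\Big(\alpha_i+\Big(\frac{\xi_1}{X_1},\frac{\xi_2}{X_2},\frac{\xi_3}{X_3}\Big)\Big)\,d\xi .$$
Apply \eqref{weights} and H\"older's inequality, and use the periodicity of $f_Z$. Since each $X_\nu\ge1/4$, we obtain
$$|U_i'|^6\ll\int_{[0,1]^3}|f_Z(z)|^6\prod_{\nu=1}^3\frac{X_\nu}{1+X_\nu^2\|z_\nu-\alpha_{i\nu}\|^2}\,dz .$$
We bound the second and third factors by $X_2$ and $X_3$, and sum over $\mathcal I$ using \eqref{spacing}. As $X_1X_2X_3=M^3$, Lemma~\ref{sixth} gives
$$\sum_{i\in\mathcal I}|U_i'|^6\ll M^{3+\eps}\int_{[0,1]^3}|f_Z(z)|^6\,dz\ll\Lambda^3Z^{1/2}M^{27/4+\eps}.$$
Thus \eqref{holder} is $O(\Lambda^{1/2}M^{47/24+\eps})$. Summing over $Z$ completes the proof.
\end{proof}

It remains to account for the long lines. A long line meets the quadric $D=h$ in at least three points, so it is contained in that quadric. Its direction is rational and isotropic, and is therefore given by a primitive vector $(s^2,rs,r^2)$ with $\gcd(r,s)=1$ and $s\ge0$. Every point $(A,B,C)$ of the line is orthogonal to this vector, that is,
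$$Ar^2-2Brs+Cs^2=0 .$$
If $s=0$, then $A=0$ on the line and $h=B^2$. If $s>0$, then $(B-Ar/s)^2=h$, so that the line is
\begin{equation}\label{line}
\mathcal L(r/s,j)=\Big\{\Big(A,\ \frac rsA+j,\ \frac{r^2}{s^2}A+\frac{2rj}s\Big):A\in\R\Big\}
\end{equation}
for an integer $j$ with $j^2=h$. The same description applies to the image of a long line under $\gamma_i$.

In either case $h$ is a square. So if $h$ is not a square there are no long lines, and there are also no exceptional points. Then \eqref{dissection} reads $T_h(K,W)=\sum_iU_i$, and Lemma~\ref{large-sieve} proves Proposition~\ref{expsum}, part~\ref{exp1}.

\section{The Case $h=j^2$}\label{square}

Suppose now that $h$ is a square. Then $\Lambda=K^{1/72}$, and the square roots $j$ of $h$ satisfy $|j|\le K^{1/120}$. For each $i$, let $\mathcal E_i$ be the set of lines of the form $\gamma_i\cdot\mathcal L$, with $\mathcal L$ a long line for $\cB_{Z_i}$, that contain a point $q\in V_h$ with $\omega_i(q)\ne0$. Such a point has $A>0$, so these lines have the form \eqref{line}.

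\begin{lemma}\label{lines}
The sets $\mathcal E_i$ have the following properties.
\begin{enumerate}
\item\label{lines1} If $\mathcal L(r/s,j)\in\mathcal E_i$, then $s^2\ll K/\Lambda$ and $|r/s-t_i|\le2/M$.
\item\label{lines2} A point $q\in V_h$ with $\omega_i(q)\ne0$ lies on at most one line of $\mathcal E_i$.
\item\label{lines3} Such a point is exceptional if and only if it lies on a line of $\mathcal E_i$ with $s=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A line in $\mathcal E_i$ has more than $\Lambda$ integer points with $A\ll K$, and the values of $A$ at consecutive integer points differ by $s^2$. Hence $s^2\ll K/\Lambda$. On the line we have $t=r/s+j/A$, and at some point of it $|t-t_i|\le1/M$ and $A\ge K/2$. This gives part~\ref{lines1}.

On $\mathcal L(r/s,j)$ we have $r/s=(B-j)/A$. So two distinct lines through $q$ must be $\mathcal L(r/s,j)$ and $\mathcal L(r'/s',-j)$, with $j\ne0$. If both are in $\mathcal E_i$, then
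$$\frac\Lambda K\ll\frac1{ss'}\le\Big|\frac rs-\frac{r'}{s'}\Big|=\frac{2|j|}A\ll\frac{K^{1/120}}K .$$
This is impossible for large $K$, and part~\ref{lines2} follows.

By definition, $q$ is exceptional if and only if it lies on a line $\mathcal L(r,j)$ with $r\in\Z$. We must check that this line is in $\mathcal E_i$ when $\omega_i(q)\ne0$. It has an integer point for each integer $A$. At all of its points with $K/2\le A\le2K$ we have $|t-t_i|\le1/M+4|j|/K\le2/M$, and so $\max_\nu|y_\nu|\le20$ by \eqref{y-coords}. By the choice of $c_*$, these points lie in $\gamma_i\cdot\cB_{Z_i}$. There are more than $\Lambda$ integer points among them, as required.
\end{proof}

By Lemma~\ref{lines}, the inner sum in \eqref{dissection} is equal to
\begin{equation}\label{split}
U_i+\sum_{\substack{\mathcal L(r/s,j)\in\mathcal E_i\\ s\ge2}}\ \ \sum_{\substack{q\in\mathcal L(r/s,j)\cap\Z^3\\ q\text{ admissible}}}\omega_i(q)\,e(\Phi(q)).
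\end{equation}
Consider one of the lines in \eqref{split}. Its integer points with $3\mid A$ and $2\mid B$ form at most six arithmetic progressions with common difference $6(s^2,rs,r^2)$. Use \eqref{linear} with $t_*=r/s$. Along each progression, the linear part of $\Phi$ changes by $-r^3/s$ at each step, and the remaining part is $j^3/3A^2$. Since $t=r/s+j/A$ is monotone in $A$, the function $\omega_i(q)\,e(j^3/3A^2)$ has total variation $O(1)$ along the line. The number $r^3/s$ is not an integer, because $s\ge2$ and $\gcd(r,s)=1$. By partial summation, the sum over the line is $O(\|r^3/s\|^{-1})$.

By part~\ref{lines1} of Lemma~\ref{lines}, a given line belongs to $\mathcal E_i$ for $O(1)$ values of $i$, and $|r|\le3s$. There are at most two values of $j$. Using once more the bound for the number of cube roots, we see that the total contribution of the lines to \eqref{dissection} is
$$\ll\sum_{2\le s\ll(K/\Lambda)^{1/2}}\ \sum_{\substack{|r|\le3s\\ \gcd(r,s)=1}}\Big\|\frac{r^3}s\Big\|^{-1}
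\ll\sum_{s\ll(K/\Lambda)^{1/2}}s^{1+\eps}\ll\frac{K^{1+\eps}}\Lambda .$$
Together with Lemma~\ref{large-sieve}, this gives
$$T_h(K,W)\ll\Lambda^{1/2}K^{47/48+\eps}+\Lambda^{-1}K^{1+\eps}\ll K^{71/72+\eps}.$$
This proves Proposition~\ref{expsum}, part~\ref{exp2}.

\section{The Asymptotic Formula and the Application to Mordell Curves}\label{final}

\begin{proof}[Proof of Proposition~\ref{smooth}]
We may assume that $N$ is large and $\eps$ is small. By \eqref{expansion} and Lemma~\ref{secondary}, the error in \eqref{smooth-formula} is $O(1+\delta N^{3/4}+|\Sigma|)$, where
$$\Sigma=\delta\sum_{k\ge1}\widehat\phi(\delta k)\big(S(k)-R(k)\big).$$
Insert a smooth partition of unity $1=\sum_K\chi(3k/K)$, where $K\ge1$ runs over the powers of two and $\chi$ is supported in $[1/2,2]$. Since $S(k)$ and $R(k)$ are $O(N)$ and $\widehat\phi$ decays rapidly, the terms with $K>N^\eps/\delta$ contribute $O(1)$.

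Fix $K\le N^\eps/\delta$ and put $H=KN^{\eps-1/2}$. We have $K\le N^{36/71+\eps}$ and $\frac{36}{71}\cdot\frac{59}{60}<\frac12$, so $H\le K^{1/60}$. By \eqref{G-hat}, we may restrict to $|h|\le H$ in Lemma~\ref{transform}, and to $j^2\le H$ in \eqref{def-R}, with an error $O(1)$ in each case.

In this range $2|j|<A$. So the pairs $(r\bmod2,\,j)$ with $kr+j$ even list the admissible exceptional points, with $B$ taken modulo $2A$, without repetition. By \eqref{exc-phase}, at these points $e(\Phi(q))=1+O(K^{-1})$. Hence the part of $\Sigma$ that corresponds to $K$ is
\begin{equation}\label{dyadic}
\ll1+\delta N^{3/4}K^{-1/2}\Big(\sum_{|h|\le H}|T_h(K,W_h)|+1+H^{1/2}\Big),
\end{equation}
where
$$W_h(z)=\chi(z)\,z^{-1/2}\,\widehat\phi\Big(\frac{\delta Kz}3\Big)\,G_0\Big(\frac{hN^{1/2}}{2Kz}\Big).$$
Since $\widehat\phi$ and $G_0$ are Schwartz functions, each derivative of $W_h$ is bounded uniformly in $h$, $K$, $N$ and $\delta$. The range $|h|\le H$ contains $O(H)$ nonsquares and $O(1+H^{1/2})$ squares. By Proposition~\ref{expsum}, the expression \eqref{dyadic} is
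$$\ll1+\delta N^{3/4+\eps}K^{-1/2}\Big(HK^{47/48}+(1+H^{1/2})K^{71/72}\Big).$$
This is an increasing function of $K$. Summing over $K$, we find that
$$\Sigma\ll N^\eps\Big(1+N^{1/4}\delta^{-23/48}+N^{1/2}\delta^{1/72}+N^{3/4}\delta^{37/72}\Big).$$

Put $Q=\delta N^{36/71}\ge1$. After division by $\delta N$, the last three terms in parentheses become $Q^{-71/48}$, $Q^{-71/72}$ and $(\delta N^{18/35})^{-35/72}$. Each is at most $Q^{-35/72}$. Finally, $1+\delta N^{3/4}\ll N^{3/4}\delta^{37/72}$. The Proposition follows.
\end{proof}

The trivial solutions $(t^2,t^3)$ contribute
$$\phi(0)\sum_{t\ge1}w(t^2/N)=\phi(0)\int_0^\infty w(u^2/N)\,du+O(1)$$
to the left side of \eqref{smooth-formula}. Up to $O(1)$, this is the term $l=0$ on the right side. Let $\mu_{N,\delta}$ be the measure on $(0,\infty)\times\R$ that has a mass $(\delta N)^{-1}$ at the point
$$(\xi,z)=\Big(\frac xN,\ \frac{x^{3/2}-y}\delta\Big)$$
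for each pair of integers with $x\ge1$ and $y\ne x^{3/2}$. For fixed $\eta>0$ and $N^{-36/71+\eta}\le\delta\le1$, Proposition~\ref{smooth} gives
\begin{equation}\label{measure}
\int w(\xi)\phi(z)\,d\mu_{N,\delta}=\int w\int\phi+\frac1{\delta N^{1/2}}\sum_{l\ne0}c_l\int_0^\infty w(v^2)\,\phi\Big(\frac{3l^2}{8v\delta N^{1/2}}\Big)\,dv+o(1)
\end{equation}
as $N\to\infty$, uniformly in $\delta$. Only the terms with $l^2\ll\delta N^{1/2}$ occur. So the second term on the right is always $O(1)$. It vanishes if $\delta N^{1/2}$ is small, and it tends to zero if $\delta N^{1/2}\to\infty$. Choosing $w$ and $\phi$ to be nonnegative majorants, we obtain
\begin{equation}\label{upper}
\#\{(x,y)\in\Z^2: N<x\le2N,\ 0<|x^{3/2}-y|\le\delta\}\ll_\eta\delta N+N^{35/71+\eta}.
\end{equation}
This holds for all $N\ge1$ and $\delta>0$. Indeed, for smaller $\delta$ it follows by monotonicity, and for $\delta>1$ it is trivial.

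\begin{proof}[Proof of Theorem~\ref{main}]
Let $141/142<\theta\le3/2$ and take $\delta=N^{\theta-3/2}$. Since $141/142-3/2=-36/71$, equation \eqref{measure} applies. If $N<x\le2N$, $y>0$ and $|x^3-y^2|\le\kappa x^\theta$, then $x^{3/2}+y=2x^{3/2}+O(1)$. Hence in the coordinates $(\xi,z)$ our conditions take the form
\begin{equation}\label{region}
1<\xi\le2,\qquad |z|\le\frac\kappa2\,\xi^{\theta-3/2}(1+o(1)).
\end{equation}

Suppose that $\theta\ne1$. By \eqref{measure}, the positive measures $\mu_{N,\delta}$ converge vaguely to Lebesgue measure. The boundary of the limiting region in \eqref{region} has measure zero. Therefore the number of solutions with $N<x\le2N$ is asymptotic to
$$\kappa N^{\theta-1/2}\int_1^2\xi^{\theta-3/2}\,d\xi .$$
Sum this over $N=X/2,X/4,\dots$. Since $\theta>1/2$, the terms are dominated by a convergent geometric series, and we obtain part~\ref{main1}. Part~\ref{main3} follows from part~\ref{main1} on increasing $\theta$ to $141/142+\eps$.

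Suppose that $\theta=1$, so that $\delta N^{1/2}=1$. The limit of $\mu_{N,\delta}$ is now the sum of Lebesgue measure and of the measures $c_l\,dv$ on the curves $(\xi,z)=(v^2,3l^2/8v)$, for $l\ne0$. Over the interval $1<\xi\le2$, such a curve lies inside the limiting region if $3l^2<4\kappa$, and outside it if $3l^2>4\kappa$. Equality is excluded by hypothesis. So the number of solutions with $N<x\le2N$ is asymptotic to
$$\Big(2\kappa+\sum_{0<|l|\le\lambda}c_l\Big)\big((2N)^{1/2}-N^{1/2}\big).$$
The sum over $l$ is $\lambda+\lfloor\lambda/2\rfloor$. Summing over $N$ as before gives part~\ref{main2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mordell}]
If $x\le2Y^{1/3}$ and $|x^3-y^2|\le Y$, then $x\ge-Y^{1/3}$ and $|y|\le3Y^{1/2}$. This gives $O(Y^{5/6})$ pairs. For the other pairs we may assume that $y>0$. If $N<x\le2N$, then $0<|x^{3/2}-y|\le YN^{-3/2}$, so by \eqref{upper} there are $O(YN^{-1/2}+N^{35/71+\eps})$ pairs. Summing over dyadic values of $N$ between $2Y^{1/3}$ and $X$ proves part~\ref{cor1}.

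For part~\ref{cor2} we may assume that $\tau>0$. Take $X=Y^\tau$, and note that $35\tau/71<1$.

Finally, assume \eqref{hall}. Then every solution of $0<|x^3-y^2|\le Y$ has $x\ll Y^{2+\eps}$, so by part~\ref{cor1} there are $O(Y^{70/71+\eps})$ solutions in all. This is the first assertion of part~\ref{cor3}. An elliptic curve over $\Q$ is determined up to isomorphism by the invariants $c_4,c_6$ of a minimal Weierstrass model. These are integers, and $c_4^3-c_6^2$ is $1728$ times the minimal discriminant. The second assertion follows.
\end{proof}

\end{document}
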